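# Transcendental attractor points of quintic threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that all but finitely many attractor points of the mirror quintic are transcendental. Since attractor points are dense, Moore's attractor conjecture is false for Calabi–Yau threefolds. A recent theorem of OpenAI on relations among periods forces the 2-adic Galois representation of an algebraic attractor to be reducible. By studying the Picard–Fuchs equation at the prime 2, we prove that only finitely many fibres have this property.

## 1 Introduction

A Calabi–Yau threefold $X$ is an *attractor* if $H^{3,0}(X)\oplus H^{0,3}(X)$ contains a non-zero rational class. It has *rank two* if this plane is defined over $\mathbb Q$. G. Moore conjectured in [Mo1, §8.2] that every attractor is defined over a number field.

Y. H. J. Lam [La] proved the conjecture for certain moduli spaces which are Shimura varieties. Lam and A. Tripathy [LT] disproved its analogue in high odd dimensions, assuming the Zilber–Pink conjecture. They expect algebraic attractors to be Zariski dense only in the Shimura case [LT, Conjecture 1.1.4]. Their method uses periods of abelian varieties and leaves open the original case of threefolds. Rank two attractors are expected to be rare (see [COES], [CS]), and a numerical search reported in [Mo2] found none for the mirror quintic.

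In this article we settle the case of threefolds. Consider the family
$$X_\psi:\quad x_1^5+\cdots+x_5^5-5\psi\,x_1\cdots x_5=0,\qquad \Delta:=\psi^5-1\neq0,$$
with its residue 3-form $\Omega$. The group $\Gamma=\{\zeta\in\mu_5^5:\prod\zeta_i=1\}/\mu_5$ acts on $X_\psi$, and the mirror quintic $\tilde X_\psi$ is a crepant resolution of $X_\psi/\Gamma$. The symplectic space
$$V_\psi:=H^3(X_\psi,\mathbb Q)^\Gamma=H^3(\tilde X_\psi,\mathbb Q)$$
has Hodge numbers $1,1,1,1$. Since $\Omega$ is invariant, $X_\psi$ is an attractor if and only if $\tilde X_\psi$ is. We then call $\psi$ an *attractor point*.

**Theorem 1.**

1. *The attractor points are dense in $\mathbb C\setminus\mu_5$, and only finitely many of them are algebraic.*
2. *At all the others, neither $X_\psi$ nor $\tilde X_\psi$ can be defined over a number field. In particular Moore's conjecture is false.*
3. *For all but finitely many algebraic $\psi$, the coordinates of $\Omega$ in a basis of $V_\psi$ are linearly independent over $\mathbb Q$.*

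Call an algebraic $\psi$ *reducible* if $V_\psi\otimes\mathbb Q_2$ contains a line, or a non-degenerate plane, which is stable under an open subgroup of $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q(\psi))$. The following statement of Zilber–Pink type imposes no bound on the degree of $\psi$.

**Theorem 2.** *There are only finitely many reducible $\psi\in\bar{\mathbb Q}$.*

Theorem 1 follows from Theorem 2 and the period theorem of [OA], stated as Theorem 3 below. That paper is an unrefereed preprint of December 2026. We quote its theorem from the accounts in [Wa1], [Wa2], [Is], and we have not checked its proof. It enters only through Corollary 1, and Theorem 2 is independent of it.

The plan of combining transcendence with unlikely intersections is that of [LT]. Our separate treatment of ramified and unramified points follows the work of R. Coleman [Co2] and A. Buium [Bu] on torsion points. The link between Frobenius and the Yukawa coupling comes from [KSV]. Y. Fu [Fu] studies rank two attractors as fixed points of Frobenius lifts.

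In §2 we show that algebraic attractor points are reducible. In §3 we describe the family over the 2-adic numbers. In §4 we examine each residue disc and prove both theorems. The last section contains an application to hypergeometric series and some remarks.

## 2 Attractors and Galois representations

### 2.1 Relations among periods

Let $Z$ be a smooth projective variety over a number field $K\subset\mathbb C$, and put $H=H^n(Z(\mathbb C),\mathbb Q)$. Let $G_2$ be the identity component of the Zariski closure of the Galois image in $\mathrm{GL}(H\otimes\mathbb Q_2)$. Let $G\subset\mathrm{GL}(H)$ be the smallest $\mathbb Q$-subgroup containing $G_2$.

**Theorem 3** ([OA, Theorem 7.3]). *Let $\Pi$ be the matrix of $H^n_{\rm dR}(Z/K)\otimes\mathbb C\to H\otimes\mathbb C$ in an algebraic de Rham basis and a rational Betti basis. A polynomial over $\bar{\mathbb Q}$ which vanishes at $\Pi$ vanishes at $g\Pi$ for every $g\in G(\mathbb C)$.*

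For $\omega\in H\otimes\mathbb C$, let $T(\omega)$ be the smallest $\mathbb Q$-subspace of $H$ whose complexification contains $\omega$.

**Corollary 1.** *If $\omega\in H^n_{\rm dR}(Z/K)$, then $T(\omega)\otimes\mathbb Q_2$ is stable under an open subgroup of the Galois group.*

*Proof.* The equations of $T(\omega)$ are linear relations among the entries of $\Pi$. Hence $g\omega\in T(\omega)\otimes\mathbb C$ for $g\in G(\mathbb Q)$, and $gT(\omega)=T(\omega)$ by minimality. Finally, $G(\mathbb Q)$ is Zariski dense in the connected group $G$. ∎

### 2.2 Algebraic attractors

**Proposition 1.** *Let $\psi$ be algebraic. If $T(\Omega)\ne V_\psi$, or if $\psi$ is an attractor point, then $\psi$ is reducible.*

*Proof.* Put $V=V_\psi$. The space $T(\Omega)\otimes\mathbb C$ contains the non-degenerate plane $\langle\Omega,\bar\Omega\rangle$. So if $T(\Omega)\neq V$, either $T(\Omega)$ is a non-degenerate plane or $T(\Omega)^\perp$ is a line. In both cases Corollary 1 applies.

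Assume now that $T(\Omega)=V$ and that $\lambda\Omega=\gamma+i\xi$, with $0\ne\gamma\in V$ and $\xi$ real. Then $T(\xi)+\mathbb Q\gamma=V$.

Complex conjugation identifies $V_{\bar\psi}$ with $V$, changes the sign of the pairing, and takes the holomorphic form of $X_{\bar\psi}$ to $\bar\Omega$. We apply Corollary 1 to $X_\psi\times X_{\bar\psi}$ and the space $T=T(\Omega\otimes\bar\Omega)\subset V\otimes V$. Write $a\wedge b=a\otimes b-b\otimes a$. Taking real and imaginary parts gives
$$T=T(\gamma\otimes\gamma+\xi\otimes\xi)\ \oplus\ \gamma\wedge V .$$

Let $\mathfrak g\subset\mathfrak{sp}(V)\oplus\mathfrak{sp}(V)$ be the stabilizer of $T$. It is invariant under exchange of the factors, so
$$\mathfrak g=\{(A,A):A\in\mathfrak k\}\oplus\{(B,-B):B\in\mathfrak p\}$$
for subspaces $\mathfrak k,\mathfrak p\subset\mathfrak{sp}(V)$ with $[\mathfrak k,\mathfrak p]\subset\mathfrak p$. The Galois group acts by similitudes on both factors. Hence its Lie algebra lies in $\mathfrak g\otimes\mathbb Q_2$ up to scalars. It is therefore enough to find a line or a non-degenerate plane in $V$ stable under $\mathfrak k+\mathfrak p$.

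The elements of $\mathfrak k$ preserve $\gamma\wedge V$, so $\mathfrak k\gamma\subset\mathbb Q\gamma$. If also $\mathfrak p\gamma\subset\mathbb Q\gamma$, we are done.

Otherwise take $B\in\mathfrak p$ with $\gamma':=B\gamma\notin\mathbb Q\gamma$. The operator $B\otimes1-1\otimes B$ exchanges symmetric and alternating tensors. Apply it once to $\gamma\otimes\gamma+\xi\otimes\xi$ and twice to $\gamma\wedge v$. Modulo $\gamma$ we obtain
$$B\xi\wedge\xi\equiv0,\qquad B\gamma'\wedge v\equiv2\,\gamma'\wedge Bv\quad(v\in V).\tag{1}$$

The choice $v=\gamma'$ gives $B\gamma'\equiv2c\gamma'$ for some $c\in\mathbb Q$. Then (1) says that $(B-c)V\subset\langle\gamma,\gamma'\rangle$. So $B$ has trace $2c$ on this plane and trace $2c$ on the quotient, whence $c=0$. Since $\xi\notin\langle\gamma,\gamma'\rangle\otimes\mathbb C$, the first relation in (1) now gives $B\xi\in\mathbb C\gamma$. Such elements $B$ span $\mathfrak p$, so $\mathfrak p\xi\subset\mathbb C\gamma$.

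Thus $\{v\in V:\mathfrak pv\subset\mathbb Q\gamma\}$ contains $T(\xi)$ but not $\gamma$. It is therefore a hyperplane $\delta^\perp$ with $\langle\gamma,\delta\rangle\ne0$. In particular $\mathfrak p\delta\subset\mathbb Q\gamma$. For $w\in\delta^\perp$ and $B\in\mathfrak p$ we have $\langle B\gamma,w\rangle=-\langle\gamma,Bw\rangle=0$, so $\mathfrak p\gamma=\mathbb Q\delta$. As $\mathfrak k$ preserves $\mathfrak p$ and $\mathbb Q\gamma$, it preserves $\mathbb Q\delta$. The plane spanned by $\gamma$ and $\delta$ is the required one. ∎

## 3 The family at the prime 2

Let $W=W(\bar{\mathbb F}_2)$ and $K_0=W[1/2]$, and normalize $\mathrm{ord}(2)=1$. All Frobenius lifts $\phi$ are semilinear over $W$.

### 3.1 The Picard–Fuchs equation

The Picard–Fuchs equation of $\Omega$ is (see [COGP])
$$(\Delta\Omega'')''+(5\psi^3\Omega')'+\psi\Omega=0.\tag{2}$$
Put $v_3=\Omega$, $v_2=\Omega'$, $v_1=\Delta\Omega''$ and $v_0=v_1'+5\psi^3v_2$. Then
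$$v_3'=v_2,\qquad v_2'=v_1/\Delta,\qquad v_1'=v_0-5\psi^3v_2,\qquad v_0'=-\psi v_3.\tag{3}$$

By (3) and Griffiths transversality, the only non-zero pairings are $\langle v_2,v_1\rangle=-\langle v_3,v_0\rangle$, and this number is constant. It is the constant in the Yukawa coupling of [COGP], a power of 5 up to sign. Hence the $v_i$ form a basis of the invariant de Rham cohomology over $W[\psi,1/\Delta]$, with $F^i=\langle v_i,\dots,v_3\rangle$.

Let $M$ be the free $W[\psi]$-module on this basis, with its logarithmic connection. We also write $M$ for its base changes. The residue at a root of $\Delta$ is nilpotent of rank one. The monodromy at $\infty$ is maximally unipotent.

### 3.2 Frobenius and comparison

Where $\Delta$ is invertible, each lift $\phi$ gives a horizontal map $\Phi:\phi^*M\to M$, which multiplies the pairing by 8. We write $\Phi(m)$ for $\Phi(\phi^*m)$. We use the theorem of Mazur and Ogus [BO1, Theorem 8.26], which holds at every prime:

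**(MO)** *The module $M^i=\Phi^{-1}(2^iM)$ reduces modulo 2 to $\phi^*F^i$, and $2^{-i}\Phi(M^i)$ reduces to the $i$-th step of the conjugate filtration. The elementary divisors of $\Phi$ are $1,2,4,8$.*

The family has $\Gamma$-equivariant semistable models near its singular fibres.

- At $\psi^5=1$ there are 125 nodes. The Hessian of each has determinant $5^7$, so they remain nodes modulo 2. Pull back to the curve $s^2=\Delta$, $\psi\ne0$, which is smooth over $W$, and blow up the nodes.
- At $\infty$ the family has local equations $y_1\cdots y_r=xy$, where $x=1/\psi$ and $y$ is a unit or a further coordinate. Blow up the five components of the central fibre in turn.

On a residue disc of $\mathbb P^1$ choose a parameter $x$ over $W$. We take $x=\psi$ on the disc of $0$, $x=1/\psi$ on the disc of $\infty$, and $x=\Delta$ on the five *conifold discs* around $\mu_5$. Put $\phi(x)=x^2$. Let $D$ be the fibre at $x=0$, over $K_0$, of the extension with nilpotent residue. It carries a Frobenius $\varphi$ and the residue $N$, with $N\varphi=2\varphi N$.

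We recall the comparison theorems in the form we need. See [BO2] for good reduction, [HK, §5] for the comparison with de Rham cohomology, and [Ts], [Ni] for étale cohomology.

**(C)** *Every $m\in\ker N$ extends to a horizontal section $m(x)$ on $|x|<1$, compatibly with Frobenius. Let $\tau\in\bar{\mathbb Q}_2$ lie in the disc, with $\tau^5\ne1$. Over a finite extension of $K_0(\tau)$ the representation $V_\tau\otimes\mathbb Q_2$ is semistable. Its $(\varphi,N)$-module, with the pairing, is $D$, up to rescaling $N$. The image of $m\in\ker N$ in the de Rham cohomology of $X_\tau$ is the value of $m(x)$ at $\tau$.*

### 3.3 The slope filtration

Let $\Lambda$ and $\Lambda^\circ$ be the 2-adic completions of $W[\psi,1/\psi]$ and $W[\psi,1/(\psi\Delta)]$. On $\Lambda$ take the lift with $\phi(\Delta)=\Delta^2$.

By the first semistable model, the entries of $\Phi$ lie in $\Lambda[1/2]\oplus s\Lambda[1/2]$. They also lie in $\Lambda^\circ$, and hence in $\Lambda$. Since $\Lambda/2\to\Lambda^\circ/2$ is injective, congruences for $\Phi$ can be checked over $\Lambda^\circ$.

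Put
$$w_0=\psi v_0+v_1+\psi^3v_3,\qquad w_1=\psi^2v_1+\psi\Delta v_2+\Delta v_3 .$$

**Lemma 1.** *Over $\Lambda$ there is a filtration $U_0\subset U_1\subset U_2\subset U_3=M$ by horizontal $\Phi$-stable subbundles with the following properties.*

1. *It is opposite to $F^\bullet$, and $2^{-i}\Phi$ is an isomorphism on the line bundle $U_i/U_{i-1}$.*
2. *Modulo 2 we have $U_0=\langle w_0\rangle$ and $U_1=\langle w_0,w_1\rangle$.*
3. *$\Phi(F^i)\subset2^iM+U_{i-2}$. Over $\Lambda^\circ$ this holds for every lift $\phi$.*

*Proof.* Modulo 2, formulas (3) give
$$w_0'=0,\qquad w_1'=\psi w_0,\qquad v_1''=\psi w_1/\Delta,\qquad v_3''=v_1/\Delta.\tag{4}$$
So the $p$-curvature $m\mapsto m''$ is nilpotent with a single Jordan block. It lowers the conjugate filtration [Ka1]. That filtration is therefore
$$\langle w_0\rangle\subset\langle w_0,w_1\rangle\subset w_0^\perp .$$
The $v_0$-coefficient of $w_0$ is $\psi$, and the $(v_0,v_1)$-minor of $(w_0,w_1)$ is $\psi^3$. Hence this flag is opposite to $F^\bullet$ wherever $\psi\neq0$. By (MO) and [De, §1.3], the slopes are $0,1,2,3$ at all points with $\psi\Delta\ne0$.

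Consider next a root of $\Delta$. Modulo 2 the map $\Phi$ kills $F^1$. On $M/F^1$ it is given by the Hasse–Witt invariant, that is, by the coefficient $-5\psi$ of $x_1\cdots x_5$ in the equation. So the slope $0$ occurs exactly once, and by duality so does the slope $3$. The other two slopes are $(1,2)$ or $(\frac32,\frac32)$. Since $N\ne0$ lowers slopes by one, they are $(1,2)$.

The Hodge–Newton filtration [Ka2, Theorem 2.4.2] now gives the $U_i$. Its construction uses only $\Phi$: the determinant of $U_{j-1}$ is the unit root line of $2^{-j(j-1)/2}\wedge^j\Phi$. So it applies over all of $\Lambda$. Over $\Lambda^\circ$ the $U_i$ are horizontal, are independent of the lift, and reduce to the conjugate filtration. This proves 1 and 2.

On $M/U_{i-2}$ the map $\Phi$ is divisible by $2^{i-1}$. By (MO) we have $\phi^*F^i\subset M^i+2\phi^*M$. This proves 3. ∎

### 3.4 Canonical coordinates

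Let $\mathcal B$ be the 2-adic completion of the union of the finite étale covers of $\Lambda^\circ$ in a universal cover. We work either over $\mathcal B$ or over the ring $R=W[[x]]$ of a residue disc with $|\psi|=1$. If $\Delta$ is a unit on the disc, a point of the cover gives an embedding $\mathcal B\subset R$.

Over both rings, unit root crystals are trivial. So there is a generator $u_i$ of $U_i\cap F^i$ whose class in $U_i/U_{i-1}$ is horizontal and fixed by $2^{-i}\Phi$. By transversality,
$$\nabla u_i=\eta_i\,u_{i-1}.$$
The pairings $\langle u_3,u_0\rangle$ and $\langle u_2,u_1\rangle$ lie in $\mathbb Z_2^\times$. Differentiating $\langle u_3,u_1\rangle=0$ and rescaling $u_0$, we may assume
$$\eta_1=\eta_3=h\,d\psi,\qquad \eta_2=Y\eta_3 .$$
By (3), both $h$ and $\Delta Y$ are units.

**Lemma 2.** *Modulo 2 we have $dh/h=d\psi/\psi$ and $dY/Y=d\psi/(\psi\Delta)$.*

*Proof.* Work modulo 2. By Lemma 1 and (4), $u_0=r_0w_0$ and $u_1=r_1w_1$ with $dr_0=dr_1=0$. Hence $h=\psi r_1/r_0$.

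Write $u_3=v_3/y$. Then $u_2\equiv v_2/(yh)$ modulo $F^3$, and $u_1\equiv v_1/(\Delta Yyh^2)$ modulo $F^2$. As $\langle u_2,u_1\rangle$ is constant, so is $\Delta Yy^2h^3$. Therefore $dY/Y=d\Delta/\Delta+d\psi/\psi=d\psi/(\psi\Delta)$. ∎

Let $e_i\in D$ be the vector with $\varphi e_i=2^ie_i$ and $e_i\equiv u_i$ modulo $U_{i-1}$. On a conifold disc the image of $N$ is spanned by $u_1$, so it is the line of slope 1. There $Ne_2\ne0$ and $Ne_3=0$.

From now on $i\in\{2,3\}$, and $i=3$ on conifold discs. The horizontal section attached to $e_i$ has the form
$$e_i=u_i-z_iu_{i-1}+b_iu_{i-2}+\cdots,\qquad dz_i=\eta_i,\quad db_i=z_i\,\eta_{i-1},\tag{5}$$
where $z_i,b_i\in K_0[[x]]$ converge on the open disc.

Define $\alpha_j$ by $\Phi(u_j)=2^j(u_j+\alpha_ju_{j-1}+\cdots)$. By Lemma 1(3), $\alpha_j$ is integral. The equation $\Phi(e_i)=2^ie_i$ gives
$$\phi(z_i)-2z_i=2\alpha_i.\tag{6}$$

**Lemma 3.** *There is $q\in R$ with $R=W[[q-1]]$ and $z_i=\log q$.*

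*Proof.* Take $\phi(x)=x^2$ in (6). We get $z_i(0)\in2W$. For $q_0=\exp(z_i-z_i(0))$ we also get $\phi(q_0)/q_0^2\in1+2xR$. By the Dieudonné–Dwork lemma, $q_0\in1+xR$.

The map $\log:1+2W\to2W$ is surjective, because $\bar{\mathbb F}_2$ is algebraically closed. Take $q=\kappa q_0$ with $\kappa\in1+2W$ and $\log\kappa=z_i(0)$. Since $dq/q=\eta_i$ is a unit times $dx$, the function $q-1$ is a parameter. ∎

Let $\theta=q\,d/dq$, which is the derivation dual to $\eta_i$. Put $Y_3=Y$ and $Y_2=1/Y$. Then (5) becomes
$$\theta b_i=Y_i\log q.\tag{7}$$

## 4 Reducible fibres

Call $\tau\in\bar{\mathbb Q}_2\setminus\mu_5$ *special* if, after a finite extension, the filtered $(\varphi,N)$-module $D$ at $\tau$ satisfies one of the following conditions.

- **(I)** It is an orthogonal sum $D_1\oplus D_2$ of two subobjects of rank two. The line $F^3$ then lies in one of them, and we assume that $\Omega(\tau)$ lies in the span of $D_1$.
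- **(II)** It has a subobject of rank one whose slope and Hodge degree are both 2 or both 3.

We shall show that there are only finitely many special points.

### 4.1 The discs of infinity and zero

On the disc of $\infty$, the operator $N$ has a single Jordan block. So $D$ is indecomposable, and its only $N$-stable line has slope 0. This disc contains no special point.

**Proposition 2.** *There is no special point with $|\tau|<1$.*

*Proof.* For $\rho=1,2,3,4$, let $\epsilon_\rho$ be the horizontal section with value $\Omega^{(\rho-1)}(0)$ at $\psi=0$. We read indices modulo 5. Solving (2) gives
$$\Omega(\psi)=\sum_{m\ge1,\ 5\nmid m}a_m\psi^{m-1}\epsilon_m,\qquad a_m=\frac1{(m-1)!}\prod_{\substack{0<j<m\\ j\equiv m\ (5)}}j^5 .$$

The automorphism $x_5\mapsto\zeta x_5$ of the Fermat quintic, with $\zeta\in\mu_5$, multiplies $\epsilon_\rho$ by $\zeta^\rho$. So $\varphi\epsilon_\rho$ is a multiple of $\epsilon_{2\rho}$. By (MO) the factor has order $4-\rho$. Thus $D$ is isoclinic of slope $3/2$, which excludes (II).

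Give the vector $c\,\epsilon_\rho$ the *weight* $\mathrm{ord}(c)+s(\rho)$, where
$$s(1)=0,\qquad s(2)=-\tfrac32,\qquad s(3)=-\tfrac12,\qquad s(4)=-2 .$$
Then $\varphi$ raises all weights by $3/2$. Call $\rho$ *dominant* in a non-zero vector if its $\rho$-component has minimal weight.

*Step 1: every non-zero vector in the span of $D_1$ has two opposite dominant indices $\pm\rho$.*

By Dieudonné–Manin, $D_1$ has a basis $m,\varphi m$ with $\varphi^2m=8m$. The components $1$ and $4$ of $m$ therefore have the same weight, which lies in $\mathbb Z\cup\{\infty\}$. The components $2$ and $3$ have the same weight, which lies in $(\frac12+\mathbb Z)\cup\{\infty\}$.

So the set of dominant indices is exactly $\{1,4\}$ for one of $m,\varphi m$, and exactly $\{2,3\}$ for the other. In a linear combination of the two, the pair belonging to a summand of minimal weight remains dominant.

*Step 2: the dominant indices of $\Omega(\tau)$ form a set $\{2^K\}$ or $\{2^K,2^{K+1}\}$.*

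Let $\nu(m)=\mathrm{ord}(a_m)+s(m)$, and let $r(n)\in\{0,\dots,4\}$ be the residue of $n$ modulo 5. Suppose that $d=2^L-m\ge0$ is divisible by 5. Since $\mathrm{ord}(2^L-j)=\mathrm{ord}(j)$ for $0<j\le d$, we have
$$\mathrm{ord}(a_{2^L}/a_m)=5\,\mathrm{ord}((d/5)!)-\mathrm{ord}(d!).$$
By Legendre's formula this means
$$\nu(m)=\nu(2^L)+\sum_{k\ge1}r\big(\lfloor d/2^k\rfloor\big).\tag{8}$$

Directly, $\nu(1)=0$, $\nu(2)=\nu(3)=-\frac32$ and $\nu(4)=-3$. Formula (8) gives $\nu(8)=\nu(3)-3$ and $\nu(2^{L+4})=\nu(2^L)-6$. Hence $\nu(2^L)=-3L/2$ for all $L$.

Now let $2^K<m<2^{K+1}$. Choose $L=K+1+j$ with $0\le j\le3$ and $2^L\equiv m$ modulo 5.

- If $j=0$, then $d\ge5$. The sum in (8) contains a term 1 preceded by a term 2 or 3, so it is at least 3.
- If $j=1,2,3$, then $\lfloor d/2^K\rfloor=2,6,14$ respectively. The terms with $k\ge K$ add up to $3,5,10$.

In each case the sum is at least $3(j+1)/2$, so $\nu(m)\ge\nu(2^K)$. For $0<|\tau|<1$, the $m$-th term of $\Omega(\tau)$ therefore has strictly larger weight than the $2^K$-th term.

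The weight of the $2^K$-th term is $-3K/2+(2^K-1)\,\mathrm{ord}(\tau)$. This is strictly convex in $K$, so it is minimal at one value of $K$ or at two consecutive values. For $\tau=0$ the only dominant index is 1. This proves Step 2.

Since $2\not\equiv-1$ modulo 5, the two steps exclude (I). ∎

### 4.2 The ordinary discs

Let $\tau$ be special with $|\tau|=1$. In case (I), $D_1$ is spanned by $e_0,e_3$ or by $e_1,e_2$. The second possibility is excluded because $\Omega\notin U_2$. In case (II), $e_i(\tau)\in F^i$ for $i=2$ or $i=3$, and on a conifold disc $i=3$. In all cases (5) gives
$$z_i(\tau)=b_i(\tau)=0\tag{9}$$
for one of the indices $i$ allowed in §3.4. By Lemma 3, $q(\tau)$ is a root of unity $\zeta$ of 2-power order.

For a function $f$ of $q$, put $f^-(q)=\frac12(f(q)-f(-q))$. If $\zeta\ne\pm1$, then $-\zeta$ is conjugate to $\zeta$ over $K_0$. Hence
$$b_i^-(\zeta)=0\qquad(\zeta\neq\pm1).\tag{10}$$

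**Proposition 3.** *There are only finitely many special points with $|\tau|=|\tau^5-1|=1$.*

*Proof.* We first exclude $\zeta\ne\pm1$. We have $R=R^+\oplus R^-$, with $R^+=W[[q^2-1]]$ and $R^-=qR^+$. Modulo 2, the operator $\theta$ is zero on $R^+$ and the identity on $R^-$. In particular it is invertible on $R^-$. From (7) we get
$$b_i^-=(\theta^{-1}Y_i^-)\log q-\theta^{-2}Y_i^-,\tag{11}$$
because the difference of the two sides is both constant and odd. Modulo 2 we have $\theta^{-2}Y_i^-\equiv Y_i^-\equiv\theta Y_i$, and this is a unit by Lemma 2. So $b_i^-(\zeta)\ne0$, contrary to (10).

For $\zeta=\pm1$ we must treat all discs at once. We construct two Frobenius lifts on $\mathcal B$ for which $\alpha_i=0$.

Write $\eta_i=h_i\,d\psi$. By Lemma 2, both $h_i$ and $h_i'$ are units. Every lift is given by $\phi(\psi)=\psi^2+2\delta$ with $\delta\in\mathcal B$. Let $\phi_0$ be the lift with $\delta=0$. By (6) and Taylor's formula,
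$$\alpha_i(\phi)=\alpha_i(\phi_0)+\sum_{k\ge1}\frac{2^{k-1}}{k}\,\phi_0\!\left(\frac{h_i^{(k-1)}}{(k-1)!}\right)\delta^k\equiv\alpha_i(\phi_0)+h_i^2\delta+(h_i')^2\delta^2\pmod 2 .$$
The last quadratic polynomial defines a finite étale cover. By Hensel's lemma there are two lifts $\phi$ on $\mathcal B$ with $\alpha_i(\phi)=0$, and they are distinct on every disc.

On a disc, (6) gives $\phi(q)=\pm q^2$ for these lifts, so both signs occur. The lift $q\mapsto q^2$ fixes the point $q=1$, and the lift $q\mapsto-q^2$ fixes the point $q=-1$.

For each of the two lifts write
$$\Phi(u_i)=2^i(u_i+g\,u_{i-2}+\cdots),\qquad g\in\mathcal B[1/2].$$
We have $\phi^*\eta_i=2\eta_i$. The horizontality of $\Phi$, applied to $u_i$ and $u_{i-1}$, gives $\theta g=\alpha_{i-1}$ and $\theta\alpha_{i-1}=\phi(Y_i)-Y_i$. Hence
$$\theta^2g=\phi(Y_i)-Y_i\equiv Y_i^2-Y_i\pmod 2 .$$
By Lemma 2, $Y_i$ is not constant modulo 2. So $g\ne0$.

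Suppose that $\tau$ satisfies (9) and is fixed by $\phi$. Then $\Phi$ acts on the fibre at $\tau$, and $u_i(\tau)$ agrees with the eigenvector $e_i(\tau)$ modulo $U_{i-3}$. Therefore $g(\tau)=0$.

After scaling $g$ by a power of 2, its reduction is a non-zero function on a connected finite cover of the base curve over $\bar{\mathbb F}_2$. So the zeros of $g$ lie above finitely many residue discs. There are two indices $i$ and two lifts for each, and each lift fixes a single point of a disc. The proposition follows. ∎

### 4.3 The conifold discs

**Proposition 4.** *Each conifold disc contains only finitely many special points.*

*Proof.* Here $i=3$, and $Y$ has a simple pole at $x=0$. Since $b_3$ is analytic, (7) shows that $\log q$ vanishes there. Changing the sign of $q$ if necessary, we may assume that $q=1$ at $x=0$. Then $Y=\kappa q/(1-q)+f$, with $\kappa\in W^\times$ and $f\in R$. So
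$$Y^-=\frac{\kappa q}{1-q^2}+f^- .$$

By [Co1, Proposition 6.2], the series $\ell_j(q)=\sum_{n\text{ odd}}q^n/n^j$ extend to rigid analytic functions on the region $|q-1|>1/2$ of $\mathbb P^1$. They are odd, and they satisfy $\theta\ell_2=\ell_1$ and $\theta\ell_1=q/(1-q^2)$. Formula (11) therefore holds on the annulus $1/2<|q-1|<1$, provided we set
$$\theta^{-j}Y^-:=\kappa\ell_j+\theta^{-j}f^- .$$

By (10), every special point with $\zeta\ne\pm1$ is a zero of $\theta^{-2}Y^-$ in the region $2^{-1/2}\le|q-1|<1$. This function is non-zero because $Y^-\ne0$. It is a Laurent series in $q-1$ with bounded coefficients in the discretely valued field $K_0$. So it has only finitely many zeros in that region. ∎

### 4.4 Proof of Theorems 1 and 2

By §4.1 and Propositions 3 and 4, the set of special points is finite. To prove Theorem 2 it suffices to show that a reducible $\psi$ is special for some embedding of $\bar{\mathbb Q}$ in $\bar{\mathbb Q}_2$.

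A stable non-degenerate plane and its orthogonal complement give (I) for every embedding.

Suppose instead that a line is stable over a number field $K$, with character $\chi$. Let $n_v\in\{0,1,2,3\}$ be its Hodge degree at the place $v\mid2$, and put $n=\sum_v[K_v:\mathbb Q_2]\,n_v$. The character $\det\mathrm{Ind}_K^{\mathbb Q}\chi$ is Hodge–Tate of degree $n$. Up to a character of finite order it is therefore the $(-n)$-th power of the cyclotomic character. By Deligne's purity theorem, $2n=3[K:\mathbb Q]$. Hence $n_v\ge2$ for some $v$, and (II) holds at this place. This proves Theorem 2.

We turn to Theorem 1. Part 3 and the finiteness in part 1 follow from Theorem 2 and Proposition 1.

For the density, trivialize $V_\psi$ locally and consider the map $(\lambda,\psi)\mapsto\mathrm{Re}(\lambda\Omega)$, with $\lambda\in\mathbb C^\times$. It is a local diffeomorphism onto an open subset of $V_\psi\otimes\mathbb R$. Indeed, $\Omega$ and $\Omega'$ span $F^2$, and $\mathrm{Re}:F^2\to V_\psi\otimes\mathbb R$ is bijective. The preimage of the rational vectors is therefore dense.

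Finally, the map $\psi\mapsto[\Omega]$ is locally injective, and there are only countably many isomorphisms between two rational cohomology groups. So each of $X_\psi$ and $\tilde X_\psi$ is isomorphic to at most countably many members of its family. If it has a model over $\bar{\mathbb Q}$, then it is isomorphic to the member at $\sigma(\psi)$ for every $\sigma\in\mathrm{Aut}(\mathbb C/\bar{\mathbb Q})$. This forces $\psi$ to be algebraic and proves part 2. ∎

## 5 Other consequences and remarks

1. Put $t=(5\psi)^{-5}$, and define $\varpi_j(t)$ for $0<|t|<5^{-5}$ by
$$\sum_{n\ge0}\frac{(1+5\varepsilon)_{5n}}{(1+\varepsilon)_n^5}\,t^{n+\varepsilon}=\sum_{j\ge0}\varpi_j(t)\,\varepsilon^j .$$
Up to a common factor, $\varpi_0$, $\varpi_1/(2\pi i)$ and $\varpi_2/(2\pi i)^2$ are periods of $\Omega$ over independent rational cycles [COGP]. By Theorem 1(3), these three numbers are linearly independent over $\mathbb Q$ for all but finitely many algebraic $t$ in this disc.

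2. Theorem 1 proves the prediction of [LT, Conjecture 1.1.4] for the mirror quintic. In the Shimura case the normalized Yukawa coupling $Y$ is constant, so the proof of Proposition 3 breaks down, as it must.

3. The proof of Proposition 1 applies without change to every Calabi–Yau threefold with $b_3=4$ over a number field. To extend Theorem 1 to another one-parameter family, one only needs the analogue of Theorem 2.

4. We have not determined the finite exceptional set in Theorem 1, which may well be empty.

## References

[BO1] P. Berthelot, A. Ogus, *Notes on crystalline cohomology*, Princeton University Press, 1978.

[BO2] P. Berthelot, A. Ogus, F-isocrystals and de Rham cohomology I, *Invent. Math.* 72 (1983).

[Bu] A. Buium, Geometry of $p$-jets, *Duke Math. J.* 82 (1996).

[COES] P. Candelas, X. de la Ossa, M. Elmi, D. van Straten, A one parameter family of Calabi–Yau manifolds with attractor points of rank two, *JHEP* 10 (2020), 202.

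[COGP] P. Candelas, X. de la Ossa, P. Green, L. Parkes, A pair of Calabi–Yau manifolds as an exactly soluble superconformal theory, *Nuclear Phys. B* 359 (1991).

[CS] Y. Chen, E. Scheidegger, Rank-two attractors and modularity for a mirror bicubic, arXiv:2611.30234.

[Co1] R. Coleman, Dilogarithms, regulators and $p$-adic $L$-functions, *Invent. Math.* 69 (1982).

[Co2] R. Coleman, Ramified torsion points on curves, *Duke Math. J.* 54 (1987).

[De] P. Deligne, with L. Illusie, Cristaux ordinaires et coordonnées canoniques, in *Surfaces algébriques*, Lecture Notes in Math. 868, 1981.

[Fu] Y. Fu, $p$-adic rigidity, supercongruences, and canonical lifts in Calabi–Yau families, arXiv:2609.36045.

[HK] O. Hyodo, K. Kato, Semi-stable reduction and crystalline cohomology with logarithmic poles, *Astérisque* 223 (1994).

[Is] *Odd Ising periods and their algebraic relations*, arXiv:2612.33855, §8.

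[Ka1] N. Katz, Nilpotent connections and the monodromy theorem, *Publ. Math. IHÉS* 39 (1970).

[Ka2] N. Katz, Slope filtration of F-crystals, *Astérisque* 63 (1979).

[KSV] M. Kontsevich, A. Schwarz, V. Vologodsky, Integrality of instanton numbers and $p$-adic B-model, *Phys. Lett. B* 637 (2006).

[La] Y. H. J. Lam, The attractor conjecture for Calabi–Yau variations of Hodge structures, arXiv:2010.02063.

[LT] Y. H. J. Lam, A. Tripathy, Attractors are not algebraic, arXiv:2009.12650.

[Mo1] G. Moore, Arithmetic and attractors, arXiv:hep-th/9807087.

[Mo2] G. Moore, Les Houches lectures on strings and arithmetic, arXiv:hep-th/0401049.

[Ni] W. Nizioł, Semistable conjecture via K-theory, *Duke Math. J.* 141 (2008).

[OA] OpenAI, Monodromy and algebraic relations among periods, OpenAI Math Release preprint, December 11, 2026.

[Ts] T. Tsuji, $p$-adic étale cohomology and crystalline cohomology in the semi-stable reduction case, *Invent. Math.* 137 (1999).

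[Wa1] Z. Wang, Conditional proof of the full-denominator Lang–Rohrlich conjecture via a Fermat period matrix, arXiv:2612.21122.

[Wa2] Z. Wang, Degrees and intersections of CM elliptic period fields over the field of Gamma values, arXiv:2612.32259.
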